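\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Lip}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}

\title[Calabi-Yau metrics at arbitrary nef classes]{On the Gromov-Hausdorff limits of Calabi-Yau metrics at arbitrary nef classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Ricci-flat K\"ahler metrics on a compact Calabi-Yau manifold as the K\"ahler class decreases to an arbitrary nef class, which may be irrational and have zero volume. We show that weak convergence of the K\"ahler forms implies Gromov-Hausdorff convergence, and we identify the limit space in terms of the limit current. The dimension of the limit depends only on the nef class. It is at most twice the numerical dimension, and it vanishes exactly when the class contains a single positive current. On a hyperk\"ahler manifold of any dimension, we prove that the metrics have a Gromov-Hausdorff limit along every segment ending on the boundary of the K\"ahler cone, and that this limit depends only on the endpoint.
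\end{abstract}

\maketitle

\section{Introduction}

By Yau's theorem \cite{Yau}, every K\"ahler class on a compact K\"ahler manifold $X^n$ with $c_1(X)=0$ contains a unique Ricci-flat metric. A basic problem is to describe the metric spaces that appear when the K\"ahler class tends to a point $\alpha$ on the boundary of the K\"ahler cone.

When $\alpha^n>0$, the metrics converge smoothly off a subvariety, and the Gromov-Hausdorff limit is the completion of the limiting metric \cite{To09,CT,RZ}. For the identification of this completion with a variety, see \cite{Song,GSS}. Collins, Guo and Tong \cite{CGT} developed the corresponding theory for asymptotically conical manifolds, where the Gromov-Hausdorff limit is identified for classes pulled back from an ample line bundle. When $\alpha^n=0$ the metrics collapse. If $\alpha$ is pulled back from a K\"ahler class on the base of a holomorphic fibration, the limit is the completion of a canonical metric on the base; see \cite{GW,To10,GTZ,STZ,HT,Sz}.

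All of these results start from a variety on which the limit is expected to live, and from estimates on a Zariski open set. A general nef class of volume zero provides neither \cite[Section 3]{To25}, and the limit can have odd real dimension. Much is known for K3 surfaces \cite{FT,SZ,OT}. In particular, Fu and Ouyang \cite{FO} recently proved that on a K3 surface the limit is a point exactly when $\alpha$ is \emph{rigid}, that is, contains only one closed positive current. Tosatti \cite[Question 4.3]{To25} asks whether the Gromov-Hausdorff limit can be identified explicitly. In this paper we give such an identification for every nef class, in every dimension.

Here is the setting. Let $X$ be a compact connected K\"ahler manifold of dimension $n$ with $c_1(X)=0$ in $H^2(X,\R)$, and let $\alpha\in H^{1,1}(X,\R)$ be nef. All Ricci-flat K\"ahler metrics on $X$ have the same normalized volume measure, which we call $\mu$. We consider sequences of the following kind.

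\begin{Assumption}\label{ass}
The $\omega_i$ are Ricci-flat K\"ahler metrics with $[\omega_i]\to\alpha$, and each class $[\omega_i]-\alpha$ is pseudoeffective.
\end{Assumption}

\begin{Remark}
The main example is a \emph{ray}: $\beta$ is a K\"ahler form, $\omega_t$ is the Ricci-flat metric in $\alpha+t[\beta]$, and $t_i\downarrow0$. Assumption~\ref{ass} restricts only the manner of approach, and not $\alpha$. Some such restriction is necessary; see Section~\ref{sec:tori}.
\end{Remark}

Such a sequence subconverges weakly to a closed positive current $T\in\alpha$, which we call a \emph{limit current at $\alpha$}. With $d^c=\sqrt{-1}(\bar\partial-\partial)$, define for any closed positive $(1,1)$-current $T$
\[
\Lip(T)=\{h\in W^{1,2}(X,\R): dh\wedge d^ch\le T\}.
\]
If $T$ is a K\"ahler form, these are its $1$-Lipschitz functions. Choose a sequence $(h_k)$ that is $L^2$-dense in $\Lip(T)$, and put
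\[
d_T(x,y)=\sup_k|h_k(x)-h_k(y)|.
\]
Another choice gives the same pseudodistance outside a null subset of $X$.

\begin{Theorem}\label{thm1}
Suppose that $\omega_i$ satisfies Assumption~\ref{ass} and converges weakly to $T$. Then $(X,\omega_i,\mu)$ converges in the measured Gromov-Hausdorff sense to a compact space $(Z_T,d,m)$ that depends only on $T$. There is a Borel map $p:X\to Z_T$ with $p_*\mu=m$ such that:
\begin{enumerate}
\item $\Lip(T)=\{f\circ p: f \text{ is $1$-Lipschitz on } Z_T\}$.
\item $d_T(x,y)=d(p(x),p(y))$ for $x,y$ in a set $X'$ of full measure. Thus $Z_T$ is the completion of the metric space associated with $(X',d_T)$.
\item The distance functions $d_{\omega_i}$ converge to $d_T$ in $L^1(X\times X)$.
\end{enumerate}
\end{Theorem}

No regularity of $T$ is assumed. Our second theorem relates $Z_T$ to the class $\alpha$. Recall that the numerical dimension of $\alpha$ is $\nu=\max\{j:\alpha^j\cdot[\beta]^{n-j}>0\}$. By the \emph{dimension} of a Ricci limit space we mean its rectifiable dimension, recalled in Section~\ref{sec:limits}.

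\begin{Theorem}\label{thm2}
Let $\alpha$ be any nef class.
\begin{enumerate}
\item If $T,T'$ are limit currents at $\alpha$, there is a measure-preserving bijection $\iota$ between full-measure subsets of $Z_T$ and $Z_{T'}$, with $p'=\iota\circ p$ a.e. For each $\eps\in(0,1)$, $\iota$ is $C(n)\eps^{-1/2}$-bi-Lipschitz on a compact set of measure at least $1-\eps$. Consequently all the limits have the same dimension $N(\alpha)$.
\item $N(\alpha)=0$, that is, the limits are points, if and only if $\alpha$ is rigid.
\item If $T$ arises from a ray, there is $c>0$ such that
\[
m(\overline B(z,r))\ge c\,r^{2\nu}|\log r|^{-\nu}\qquad(z\in Z_T,\ 0<r\le 1/2).
\]
Hence $Z_T$ has Hausdorff dimension at most $2\nu$, and $N(\alpha)\le2\nu$.
\end{enumerate}
\end{Theorem}

Our third theorem removes the passage to a subsequence.

\begin{Theorem}\label{thm3}
Let $\omega_t$ be the Ricci-flat metric in $\alpha+t[\beta]$. Then $(X,\omega_t,\mu)$ has a measured Gromov-Hausdorff limit as $t\to0$ in each of the following cases.
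\begin{enumerate}
\item $X$ carries a holomorphic symplectic form, and $\alpha$ is any nef class.
\item $\alpha$ contains a closed positive current with bounded potentials, for instance a smooth semipositive form.
\item $N(\alpha)=0$ or $N(\alpha)=2\nu$.
\end{enumerate}
In cases (1) and (3) the limit does not depend on $\beta$.
\end{Theorem}

\begin{Remark}
\begin{enumerate}
\item We do not prove that the limit along a ray is unique up to isometry on every Calabi-Yau manifold. Outside the cases of Theorem~\ref{thm3}, we obtain only the weaker uniqueness of Theorem~\ref{thm2}(1). Theorem~\ref{thm1} shows that uniqueness would follow from weak convergence of the forms, which is \cite[Question 3.2(a)]{To25}.
\item Several ingredients have earlier sources. The condition $dh\wedge d^ch\le T$ comes from the complex Sobolev space of Dinh-Sibony \cite{DS}, and $d_T$ is modelled on the intrinsic distance of a Dirichlet form \cite{St}. Controlling distances on average by the K\"ahler class goes back to Demailly-Peternell-Schneider \cite{DPS}; see also Li \cite{Li}. The auxiliary Monge-Amp\`ere equations in Section~\ref{sec:geometry} are in the spirit of \cite{GPSS}, and Section~\ref{sec:unique} adapts the usual integration-by-parts proof of uniqueness.
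\end{enumerate}
\end{Remark}

The main point in Theorem~\ref{thm1} is that every $h\in\Lip(T)$ descends to a $1$-Lipschitz function on the limit. We know only that $dh\wedge d^ch\le\omega_i+dd^cw_i$ with $w_i\to0$ in $L^1$, and the trace of the error term need not be small. We remove this term by multiplying by $e^{w_i/\delta}$ and testing against vector fields smoothed by the heat flow.

The paper is organized as follows. Section~\ref{sec:prelim} collects background material and reduces Theorem~\ref{thm1} to two propositions, which are proved in Sections~\ref{sec:map} and~\ref{sec:estimates}. Section~\ref{sec:geometry} proves Theorem~\ref{thm2} and case (3) of Theorem~\ref{thm3}. Section~\ref{sec:unique} treats the other two cases, and Section~\ref{sec:examples} gives examples.

\section{Preliminaries}\label{sec:prelim}

\subsection{Positive currents}
We write $\tr_\omega\gamma=n\gamma\wedge\omega^{n-1}/\omega^n$. With our normalization, $\tr_\omega dd^cf=\Delta f$ and $\tr_\omega(df\wedge d^cf)=|\nabla f|^2$ are the Riemannian quantities. All norms $\|\cdot\|_q$, means and variances are taken with respect to $\mu$. We fix a smooth form $\theta\in\alpha$, write $\theta_u=\theta+dd^cu$, and take $\beta$ to be Ricci-flat.

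We use the following standard facts \cite{GZ}. For fixed $C$, the $C\beta$-psh functions of mean zero form a compact subset of every $L^q$, $q<\infty$, and there are $a>0$, $A>1$ such that they all satisfy
\begin{equation}\label{skoda}
\int_Xe^{a|u|}d\mu\le A.
\end{equation}
If $u_i\to u$ in this set, then $\limsup u_i\le u$ at every point. By compactness, if $S_i,S_i'$ are closed positive currents of bounded mass and $S_i-S_i'=dd^cw_i\to0$ weakly, with $w_i$ of mean zero, then $\|w_i\|_1\to0$.

Let $S_{ac}$ denote the absolutely continuous part of a closed positive current $S$. If $h\in\Lip(S)$, $\omega$ is Ricci-flat and $[\omega]-[S]$ is pseudoeffective, then
\begin{equation}\label{trace}
|\nabla h|_\omega^2\le\tr_\omega S_{ac}\ \text{ a.e.},\qquad
\int_X\tr_\omega S_{ac}\,d\mu\le n\frac{[S]\cdot[\omega]^{n-1}}{[\omega]^n}\le n.
\end{equation}

\begin{Lemma}\label{lsc}
Suppose that, on an open subset of $X$, we have $dh_j\wedge d^ch_j\le S_j$, $S_j\to S$ weakly and $h_j\to h$ in $L^2_{loc}$. Then $h\in W^{1,2}_{loc}$ and $dh\wedge d^ch\le S$.
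\end{Lemma}

\begin{proof}
The $h_j$ are bounded in $W^{1,2}_{loc}$, so they converge weakly there. For a positive test form $\Psi$, the quadratic form $\int dh\wedge d^ch\wedge\Psi$ is nonnegative and continuous, hence weakly lower semicontinuous.
\end{proof}

\begin{Lemma}\label{nonrigid}
If $\alpha$ is not rigid, there is a closed positive current $S\in\alpha$ such that $\Lip(S)$ contains a nonconstant function.
\end{Lemma}

\begin{proof}
Choose $\theta$-psh functions $u,v$ with $u-v$ nonconstant. Set $h=e^u/(e^u+e^v)$ and $S=\theta+dd^c\log(e^u+e^v)$. If $u,v$ are smooth, then
\[
S=h\theta_u+(1-h)\theta_v+h(1-h)\,d(u-v)\wedge d^c(u-v)\ge dh\wedge d^ch,
\]
since $dh=h(1-h)d(u-v)$. In general, add a local potential of $\theta$ to $u$ and $v$, mollify, and apply Lemma~\ref{lsc}.
\end{proof}

\subsection{Analysis on Ricci-flat manifolds}
Ricci-flat metrics on $X$ whose classes stay in a bounded set have uniformly bounded diameter \cite[Theorem 3.1]{To09}. Let $\omega$ be Ricci-flat with diameter at most $D$, and let $P_\tau=e^{\tau\Delta}$. In the following facts $C$ depends only on $n$; no lower bound on the volume is needed.
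\begin{enumerate}
\item[(A)] (Bishop-Gromov) $\mu(B(x,2r))\le4^n\mu(B(x,r))$, and $\mu(B(x,r))\ge(r/D)^{2n}$ for $r\le D$.
\item[(B)] (Li-Yau \cite{LY}) $\|P_\tau f\|_\infty\le C(1+D^2/\tau)^n\|f\|_1$.
\item[(C)] (Cheng, Li-Yau; see \cite{SY}) The first nonzero eigenvalue satisfies $C^{-1}\le\lambda_1\diam(X,\omega)^2\le C$.
\item[(D)] (Bochner, Kato) The semigroup $\vec P_\tau=e^{-\tau\nabla^*\nabla}$ on vector fields satisfies $\nabla P_\tau f=\vec P_\tau\nabla f$ and $|\vec P_\tau\zeta|\le P_\tau|\zeta|$.
\item[(E)] (Cheeger-Colding \cite{CC0}) There is a cutoff function $0\le\chi\le1$, equal to $1$ on $B(x,r)$ and supported in $B(x,2r)$, with $|\Delta\chi|\le Cr^{-2}$.
\item[(F)] (\cite{Bu,HK}) The maximal operator $\mathcal M$ has norm at most $C$ on $L^2$. For $h\in W^{1,2}$ and a.e.\ $x,y$,
\[
|h(x)-h(y)|\le C\,d_\omega(x,y)\big(\mathcal M|\nabla h|(x)+\mathcal M|\nabla h|(y)\big).
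\]
\end{enumerate}

If $w$ is $\omega$-psh then $\Delta w\ge-n$, so $w\le P_\tau w+n\tau$. By (B),
\begin{equation}\label{sup}
\sup_Xw\le n\tau+C(1+D^2/\tau)^n\|w\|_1\qquad\text{for all }\tau>0.
\end{equation}

\subsection{Limit spaces}\label{sec:limits}
Let $\omega_i$ satisfy Assumption~\ref{ass}. By Gromov's compactness theorem, a subsequence of $(X,\omega_i,\mu)$ converges to a compact metric measure space $(Z,d,m)$. That is, there are $\eps_i\to0$ and Borel maps $p_i:X\to Z$ with $\eps_i$-dense image such that
\[
|d(p_i(x),p_i(y))-d_{\omega_i}(x,y)|\le\eps_i,\qquad(p_i)_*\mu\to m.
\]
By (A), $m$ has full support. The next facts are used only in Section~\ref{sec:geometry}.
\begin{enumerate}
\item[(L1)] (\cite{CC3,CN}) There is an integer $N$, the dimension of $Z$, with the following property. For every $\eps>0$, a full-measure subset of $Z$ is a countable disjoint union of Borel sets $U$ that admit $(1+\eps)$-bi-Lipschitz embeddings $y:U\to\R^N$ with $y_*(m|_U)$ absolutely continuous. Thus $N$ is the least Hausdorff dimension of a set of positive measure. It is zero only if $Z$ is a point.
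\item[(L2)] (\cite{AHT}) For fixed $\tau>0$, the heat kernels of $(X,\omega_i,\mu)$ converge uniformly, via $p_i$, to the heat kernel of $(Z,d,m)$.
\item[(L3)] (\cite{Ch,AGS}) Let $f\in W^{1,2}(Z)$ have minimal gradient $|\nabla f|$. If $f$ is Lipschitz on a Borel set $U$, then a.e.\ on $U$ the function $|\nabla f|$ is the pointwise Lipschitz constant of $f|_U$. If $|\nabla f|\le1$ a.e., then $f$ has a $1$-Lipschitz representative.
\end{enumerate}

\subsection{Proof of Theorem~\ref{thm1}}
We deduce the theorem from two propositions. In both, $\omega_i$ and $T$ are as in Theorem~\ref{thm1}, and $P^i_\tau$ is the heat semigroup of $\omega_i$.

\begin{Proposition}[The limiting map]\label{prop:map}
Suppose that $(X,\omega_i,\mu)\to(Z,d,m)$. After passing to a subsequence, $p_i$ converges a.e.\ to a Borel map $p$ with $p_*\mu=m$. Moreover $f\circ p\in\Lip(T)$ for every $1$-Lipschitz function $f$ on $Z$.
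\end{Proposition}

\begin{Proposition}[Gradient estimate]\label{prop:grad}
For every $h\in\Lip(T)$ and $\tau>0$,
\[
\limsup_{i\to\infty}\ \sup_X|\nabla P^i_\tau h|_{\omega_i}\le1.
\]
\end{Proposition}

\begin{proof}[Proof of Theorem~\ref{thm1}]
From any subsequence, extract a further one that converges to some $(Z,d,m)$ and satisfies Proposition~\ref{prop:map}. This gives one inclusion in (1).

For the other inclusion, fix $h\in\Lip(T)$ and $\tau>0$. By Proposition~\ref{prop:grad}, $u_i=P^i_\tau h$ is $L_i$-Lipschitz for $\omega_i$, where $L_i\to1$. The $u_i$ have the same mean as $h$, so they are uniformly bounded. The functions
\[
g_i(z)=\inf_{x\in X}\big(u_i(x)+L_i\,d(p_i(x),z)\big)
\]
are $L_i$-Lipschitz on $Z$ and satisfy $|g_i\circ p_i-u_i|\le L_i\eps_i$. Along a subsequence they converge uniformly to a $1$-Lipschitz function $f_\tau$, and then $u_i\to f_\tau\circ p$ in $L^2$. By the spectral theorem and \eqref{trace},
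\[
\|h-u_i\|_2^2\le\tau\int_X|\nabla h|_{\omega_i}^2d\mu\le n\tau.
\]
Hence $\|h-f_\tau\circ p\|_2^2\le n\tau$. Letting $\tau\to0$ and using the Arzel\`a-Ascoli theorem, we get $h=f\circ p$ with $f$ $1$-Lipschitz. This proves (1).

Now write $h_k=f_k\circ p$. Since $m$ has full support, $L^2(m)$-convergence of $1$-Lipschitz functions is equivalent to uniform convergence. So the $f_k$ are uniformly dense among the $1$-Lipschitz functions, and $d(z,z')=\sup_k|f_k(z)-f_k(z')|$. The image under $p$ of a set of full measure is dense, so (2) follows. Part (3) follows from (2) and $p_i\to p$ by bounded convergence.

By (2), the space $(Z,d,m)$ is determined by $T$. Hence the whole sequence converges, and the same is true in (3).
\end{proof}

\section{The limiting map}\label{sec:map}

\begin{proof}[Proof of Proposition~\ref{prop:map}]
For a $1$-Lipschitz function $f$ on $Z$, put
\[
f_i(x)=\inf_{y\in X}\big(f(p_i(y))+d_{\omega_i}(x,y)\big).
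\]
Then $|f_i-f\circ p_i|\le\eps_i$, and $f_i$ is $1$-Lipschitz for $\omega_i$. Thus $df_i\wedge d^cf_i\le\omega_i$, and
\[
\int_Xdf_i\wedge d^cf_i\wedge\beta^{n-1}\le[\omega_i]\cdot[\beta]^{n-1}\le C.
\]
By Rellich's theorem for the fixed metric $\beta$, a subsequence of $f\circ p_i$ converges a.e.

Apply this to $f=d(z_k,\cdot)$, where $(z_k)$ is dense in $Z$, and take a diagonal subsequence. For a.e.\ $x$, all accumulation points of $p_i(x)$ then have the same distance to each $z_k$. So $p_i(x)$ converges to a point $p(x)$, and $p_*\mu=\lim(p_i)_*\mu=m$. For any $1$-Lipschitz $f$ we now have $f_i\to f\circ p$ in $L^2$, and Lemma~\ref{lsc} gives $f\circ p\in\Lip(T)$.
\end{proof}

\section{A priori estimates}\label{sec:estimates}

In this section we prove Proposition~\ref{prop:grad}. The main step is the following estimate, whose constant depends only on the dimension.

\begin{Lemma}\label{key}
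Let $\omega$ be a K\"ahler metric with normalized volume measure $\mu$. Let $\delta>0$, let $w\le0$ be $\omega$-psh with $\|w\|_1\le\delta^2$, and let $h\in\Lip(\omega+dd^cw)$. Then every smooth real vector field $\xi$ with $\|\xi\|_1\le1$ satisfies
\[
\int_X\xi(h)\,d\mu\le1+C(n)\sqrt\delta\,\big(\|\nabla\xi\|_2+\|\xi\|_\infty\big).
\]
\end{Lemma}

\begin{proof}
Set $v=e^{w/\delta}$, so that $0\le v\le1$. We claim that, as currents,
\begin{equation}\label{weighted}
v\,dh\wedge d^ch\le v\,\omega+\delta\,dd^cv.
\end{equation}
In a coordinate chart, denote mollification by a subscript $s$ and put $v^s=e^{w_s/\delta}$. Since $\delta\,dd^cv^s\ge v^s\,dd^cw_s$, we have
\[
v^s(dh\wedge d^ch)_s\le v^s(\omega_s+dd^cw_s)\le v^s\omega_s+\delta\,dd^cv^s.
\]
As $s\to0$, $v^s\to v$ boundedly a.e.\ and $(dh\wedge d^ch)_s\to dh\wedge d^ch$ in $L^1_{loc}$. This proves \eqref{weighted}.

In particular $\delta v$ is a bounded $\omega$-psh function. So $v\in W^{1,2}$, and $\Delta v\ge-n/\delta$. Together with $1-v\le|w|/\delta$ and $0\le v\le 1$, this gives
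\begin{equation}\label{vbounds}
\|\nabla v\|_2^2=-\int_Xv\,\Delta v\,d\mu\le\frac n\delta,\qquad\|1-v\|_2^2\le\|1-v\|_1\le\delta.
\end{equation}

Fix $\eta>0$, and put
\[
\rho=\sqrt{|\xi|^2+\eta^2},\qquad Q=\rho^{-1}(\xi\otimes\xi+J\xi\otimes J\xi).
\]
Since $|\xi|\le\rho$, $|\nabla\rho|\le|\nabla\xi|$ and $\nabla J=0$, we have $|\operatorname{div}Q|\le C|\nabla\xi|$. Also
\[
(dh\wedge d^ch)(\xi,J\xi)\ge\xi(h)^2,\qquad\rho^{-1}dd^cv(\xi,J\xi)=\langle\nabla^2v,Q\rangle.
\]
Evaluate \eqref{weighted} on $(\xi,J\xi)$, divide by $\rho$, and integrate by parts. By \eqref{vbounds},
\[
\int_Xv\,\frac{\xi(h)^2}{\rho}\,d\mu\le\|\xi\|_1-\delta\int_X\langle\nabla v,\operatorname{div}Q\rangle\,d\mu\le1+C\sqrt\delta\,\|\nabla\xi\|_2.
\]
Now $2v\,\xi(h)\le v\,\xi(h)^2/\rho+\rho$ and $\|\rho\|_1\le1+\eta$. Letting $\eta\to0$, we find
\[
\int_Xv\,\xi(h)\,d\mu\le1+C\sqrt\delta\,\|\nabla\xi\|_2.
\]
Finally $\|\nabla h\|_2^2\le n$ as in \eqref{trace}, so \eqref{vbounds} gives
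$\int_X(1-v)\xi(h)\,d\mu\le\sqrt{n\delta}\,\|\xi\|_\infty$. Adding the last two inequalities proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:grad}]
By Assumption~\ref{ass} there are closed positive currents $R_i\in[\omega_i]-\alpha$. Their masses tend to zero. Write
\[
T+R_i=\omega_i+dd^cw_i,
\]
where $w_i$ is $\omega_i$-psh of mean zero. Then $dd^cw_i\to0$, so $\|w_i\|_1\to0$. Since $\tau$ is arbitrary in \eqref{sup}, it follows that $\sup w_i\to0$. After subtracting the supremum we have $w_i\le0$ and $\|w_i\|_1\le\delta_i^2$, with $0<\delta_i\to0$. Also $h\in\Lip(\omega_i+dd^cw_i)$, because $R_i\ge0$.

Work with the metric $\omega_i$. Let $\zeta$ be any smooth vector field with $\|\zeta\|_1\le1$, and set $\xi=\vec P_\tau\zeta$. By (B), (D) and the spectral theorem,
\[
\|\xi\|_1\le1,\qquad\|\xi\|_\infty\le C_\tau,\qquad\|\nabla\xi\|_2\le\tau^{-1/2}\|\vec P_{\tau/2}\zeta\|_2\le C_\tau,
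\]
where $C_\tau$ is independent of $i$ and $\zeta$. By (D) and Lemma~\ref{key},
\[
\int_X\langle\nabla P^i_\tau h,\zeta\rangle\,d\mu=\int_X\xi(h)\,d\mu\le1+2C(n)C_\tau\sqrt{\delta_i}.
\]
The supremum of the left side over $\zeta$ is $\sup_X|\nabla P^i_\tau h|$.
\end{proof}

\section{Metric geometry of the limit}\label{sec:geometry}

We now prove Theorem~\ref{thm2}, and then treat the case $N(\alpha)=2\nu$. Throughout, $\omega_i\to T$ is as in Theorem~\ref{thm1}, and $Z=Z_T$. Objects attached to a second limit current $T'$ at $\alpha$ carry a prime, and we put
\[
G_i=(\tr_{\omega_i}T'_{ac})^{1/2}.
\]

\subsection{Comparison of two limits}
\begin{proof}[Proof of Theorem~\ref{thm2}(1)]
By \eqref{trace}, $\|G_i\|_2^2\le n$, and $|\nabla h|_{\omega_i}\le G_i$ for all $h\in\Lip(T')$. Apply (F) to the countably many functions that define $d_{T'}$. We obtain
\[
d_{T'}(x,y)\le d_{\omega_i}(x,y)\big(g_i(x)+g_i(y)\big)\quad\text{a.e.},
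\]
where $g_i=C\mathcal MG_i$ and $\|g_i\|_2\le C(n)$. Pass to a weak $L^2$ limit $g$ of the $g_i$. The functions $d_{\omega_i}$ are uniformly bounded, so they converge to $d_T$ strongly in $L^2$. Therefore
\[
d_{T'}(x,y)\le d_T(x,y)\big(g(x)+g(y)\big)\quad\text{for a.e.\ }(x,y).
\]
The same holds with $T$ and $T'$ exchanged, for some function $g'$.

Let $E_L=\{g+g'\le L\}$, so that $\mu(E_L)\ge1-C(n)L^{-2}$. Let $\Gamma_L\subset Z\times Z'$ be the support of $(p,p')_*(\mu|_{E_L})$. The inequalities $d'\le2Ld$ and $d\le2Ld'$ are closed conditions, so they hold for every pair of points of $\Gamma_L$. Thus $\Gamma_L$ is the graph of a $2L$-bi-Lipschitz map between compact sets of measure at least $\mu(E_L)$. The sets $\Gamma_L$ increase with $L$. Their union is therefore the graph of a bijection $\iota$ with $p'=\iota\circ p$ a.e., and $\iota_*m=m'$.

Such a map preserves the least Hausdorff dimension of a set of positive measure. By (L1), $Z$ and $Z'$ have the same dimension.
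\end{proof}

\subsection{Rigid classes}
\begin{Lemma}\label{perturb}
Let $\omega$ be Ricci-flat with diameter $D$. There is a K\"ahler form $\omega+dd^c\psi$, with $\psi$ of mean zero, such that $\|\psi\|_1\ge c(n)D^2$.
\end{Lemma}

\begin{proof}
Let $\Delta f=-\lambda_1f$ with $\sup|f|=1$. Since $f=e^{\lambda_1D^2}P_{D^2}f$, (B) and (C) give $\|f\|_2\ge c(n)$. By Yau's theorem we can solve
\[
(\omega+dd^c\psi)^n=(1+f/4)\,\omega^n.
\]
The arithmetic-geometric mean inequality gives
\[
\Delta\psi\ge n(1+f/4)^{1/n}-n\ge\log(1+f/4)\ge f/4-f^2/16.
\]
Multiply by $1+f$, which takes values in $[0,2]$, and integrate:
\[
\lambda_1\|\psi\|_1\ge-\lambda_1\int_Xf\psi\,d\mu=\int_X(1+f)\Delta\psi\,d\mu\ge\tfrac18\|f\|_2^2.
\]
The lemma follows from (C).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}(2)]
Suppose that $\alpha$ is rigid, and let $\psi_i$ be given by Lemma~\ref{perturb}. Both $\omega_i$ and $\omega_i+dd^c\psi_i$ converge to the unique positive current in $\alpha$. Hence $\|\psi_i\|_1\to0$, and $\diam(X,\omega_i)\to0$. This part uses only that $[\omega_i]\to\alpha$.

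If $\alpha$ is not rigid, take the nonconstant function $h$ of Lemma~\ref{nonrigid}. By \eqref{trace}, $\lambda_1(\omega_i)\Var(h)\le n$. So the diameters are bounded below, by (C).
\end{proof}

\subsection{Volumes of balls}
Put $V(t)=(\alpha+t[\beta])^n$. This polynomial has nonnegative coefficients, and its lowest term has degree $n-\nu$. Hence
\begin{equation}\label{poly}
V(Kt)\ge K^{n-\nu}V(t)\quad(K\ge1),\qquad tV'(t)\ge(n-\nu)V(t).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm2}(3)]
Write $\omega_i=\theta+t_i\beta+dd^c\varphi_i$ and $T=\theta+dd^c\varphi$ with potentials of mean zero, so that $\|\varphi_i-\varphi\|_1\to0$. Fix $z\in Z$ and $r\le1/2$, and set
\[
K=r^{-2}|\log r|>1.
\]
Choose $x_i$ with $p_i(x_i)\to z$. Let $B_i=B_{\omega_i}(x_i,r)$ and $v_i=\mu(B_i)$. Below, $C$ and $c$ are independent of $z,r,i$, and we take $i$ so large that $Kt_i\le1$. By (A), $v_i\ge cr^{2n}$.

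Choose a smooth function $F_i>0$ of mean one with $F_i\ge1/(2v_i)$ on $B_i$. By Yau's theorem there is a K\"ahler form
\[
S_i=\theta+Kt_i\beta+dd^c\psi_i,\qquad S_i^n=V(Kt_i)F_i\,\mu,
\]
with $\psi_i$ of mean zero. By \eqref{poly} and the arithmetic-geometric mean inequality,
\begin{equation}\label{lower}
\tr_{\omega_i}S_i\ge n\big(K^{n-\nu}/2v_i\big)^{1/n}\quad\text{on }B_i.
\end{equation}
On the other hand,
\[
S_i+(K-1)T=K\omega_i+dd^cw_i,\qquad w_i=\psi_i-\varphi_i+(K-1)(\varphi-\varphi_i).
\]
So $\tr_{\omega_i}S_i\le nK+\Delta w_i$ as distributions. Test this against the cutoff function of (E), and use (A) and \eqref{lower}. With $2B_i=B_{\omega_i}(x_i,2r)$, we get
\[
v_i\big(K^{n-\nu}/2v_i\big)^{1/n}\le4^nKv_i+Cr^{-2}\int_{2B_i}|w_i|\,d\mu.
\]
The functions $\psi_i$ and $\varphi_i$ are $(\theta+\beta)$-psh. So \eqref{skoda} and Jensen's inequality give
\[
\int_{2B_i}(|\psi_i|+|\varphi_i|)\,d\mu\le Cv_i\log(A/v_i)\le Cv_i|\log r|.
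\]
The remaining part of $w_i$ tends to zero in $L^1$, because $K$ is fixed, while $v_i\ge cr^{2n}$. For large $i$ we conclude that $(K^{n-\nu}/v_i)^{1/n}\le CK$, that is, $v_i\ge cK^{-\nu}$. Hence
\[
m(\overline B(z,r))\ge\limsup v_i\ge cK^{-\nu}.
\]
A family of disjoint closed $r$-balls in $Z$ thus has at most $Cr^{-2\nu}|\log r|^\nu$ members. This bounds the upper Minkowski dimension, and so the Hausdorff dimension, by $2\nu$.
\end{proof}

\subsection{Limits of maximal dimension}
\begin{Lemma}\label{energy}
Let $f$ be a bounded Borel function on $Z$. Suppose that $h=f\circ p\in W^{1,2}(X)$ and that $\int_X|\nabla h|^2_{\omega_i}d\mu$ is bounded. Then $f\in W^{1,2}(Z)$, and for every Borel set $U\subset Z$,
\[
\int_U|\nabla f|^2dm\le\liminf_{i\to\infty}\int_{p^{-1}(U)}|\nabla h|_{\omega_i}^2d\mu.
\]
\end{Lemma}

\begin{proof}
Pass to a subsequence that realizes the lower limit, and along which $p_i\to p$ a.e.\ and $|\nabla h|_{\omega_i}\rightharpoonup\gamma$ in $L^2(\mu)$. Let $\bar\gamma\circ p$ be the conditional expectation of $\gamma$ with respect to $p$. By (L2), the functions $P^i_\tau h$ and $P^i_\tau|\nabla h|_{\omega_i}$ converge uniformly, via $p_i$, to the continuous functions $P_\tau f$ and $P_\tau\bar\gamma$.

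By (D), $|\nabla P^i_\tau h|\le P^i_\tau|\nabla h|$. Integrating along minimal geodesics and passing to the limit, we see that the pointwise Lipschitz constant of $P_\tau f$ is at most $P_\tau\bar\gamma$. Letting $\tau\to0$ gives $f\in W^{1,2}(Z)$ and $|\nabla f|\le\bar\gamma$. Finally $\int_U\bar\gamma^2dm\le\int_{p^{-1}(U)}\gamma^2d\mu$, and the $L^2$ norm is weakly lower semicontinuous.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}(3)]
If $N(\alpha)=0$, all limits are points. Suppose that $N=N(\alpha)=2\nu>0$, and let $T,T'$ be limit currents along two rays, possibly different. By Theorem~\ref{thm1} it is enough to show that $\Lip(T)=\Lip(T')$. By \eqref{trace} and \eqref{poly},
\[
\|G_i\|_2^2\le n-t_iV'(t_i)/V(t_i)\le\nu.
\]

Identify $(Z,m)$ with $(Z',m')$ by $\iota$, and fix $\eps>0$. By (L1) and Theorem~\ref{thm2}(1), almost all of $Z$ is a countable disjoint union of Borel sets $U$ with $(1+\eps)$-bi-Lipschitz charts
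\[
y:(U,d)\to\R^N,\qquad y':(U,d')\to\R^N,
\]
such that $y'\circ y^{-1}$ is bi-Lipschitz. Let $M$ be its differential, regarded as a function on $U$. It is defined and invertible $m$-a.e.

Extend the components $y'_a$ to Lipschitz functions on $Z'$. For each unit vector $b\in\R^N$, the function $b\cdot y'$ agrees on $U$ with a $(1+\eps)$-Lipschitz function on $Z'$. Apply Theorem~\ref{thm1}(1) to a countable dense set of vectors $b$, and use the locality of weak derivatives. At a.e.\ point of $p^{-1}(U)$ we get
\[
|d(y'\circ p)(\xi)|^2\le(1+\eps)^2\,T'_{ac}(\xi,J\xi)\quad\text{for all tangent vectors }\xi.
\]
Taking the real trace gives $\sum_a|\nabla(y_a'\circ p)|^2_{\omega_i}\le2(1+\eps)^2G_i^2$ there. On $Z$, (L3) gives $|M|^2\le(1+\eps)^2\sum_a|\nabla y'_a|^2$ a.e.\ on $U$, where $|M|$ is the Hilbert-Schmidt norm. Apply Lemma~\ref{energy} and sum over the sets $U$:
\[
\int_Z|M|^2dm\le2\nu(1+\eps)^4=N(1+\eps)^4.
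\]
By symmetry the same bound holds for $M^{-1}$. So the singular values $s_a$ of $M$ satisfy
\[
\int_Z\sum_{a=1}^N(s_a-s_a^{-1})^2dm\le2N\big((1+\eps)^4-1\big).
\]

Now let $f$ be $1$-Lipschitz on $Z'$. By Lemma~\ref{energy}, $f\in W^{1,2}(Z)$. By (L3), its gradient on $Z$ satisfies $|\nabla f|\le(1+\eps)^2\max_as_a$. The right side tends to $1$ in measure as $\eps\to0$. Hence $|\nabla f|\le1$, and $f$ is $1$-Lipschitz on $Z$ by (L3). This shows that $\Lip(T')\subset\Lip(T)$, and the reverse inclusion follows by symmetry.
\end{proof}

\section{Uniqueness of the limit current}\label{sec:unique}

By Theorem~\ref{thm1}, the remaining cases of Theorem~\ref{thm3} will follow once we know that the limit current along a ray is unique.

\subsection{Set-up}
We write $\langle\,\cdot\,\rangle$ for the non-pluripolar product. It is closed, positive, multilinear and local in the plurifine topology, and it does not charge pluripolar sets \cite[Section 1]{BEGZ}. In degree one, $\langle\theta_u\rangle=\mathbf 1_{\{u>-\infty\}}\theta_u$. Total masses of mixed products do not decrease when the potentials become less singular \cite[Theorem 1.1]{DDL}.

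Suppose that $X$ is an irreducible hyperk\"ahler manifold, with $n=2k$ and symplectic form $\sigma$. The form $\Sigma=(\sigma\wedge\bar\sigma)^{k-1}$ is closed and weakly positive. Up to a positive factor, $q(\gamma,\gamma')=\int_X\gamma\wedge\gamma'\wedge\Sigma$ is the Beauville-Bogomolov form on $H^{1,1}(X,\R)$. We use three properties of $q$ \cite{Be,Hu,Bo}:
\begin{itemize}
\item It has signature $(1,h^{1,1}-1)$.
\item A class $\gamma$ with $q(\gamma,\gamma)>0$ and $q(\gamma,\beta)>0$ is pseudoeffective.
\item The class $\gamma$ of a closed positive current that charges no divisor satisfies $q(\gamma,\gamma)\ge0$.
\end{itemize}

We treat the following two cases together.

\emph{Case A.} The class $\alpha$ contains a positive current with bounded potentials. Put $\ell=n$, $\Sigma=1$ and $e=\nu$.

\emph{Case B.} The manifold $X$ is irreducible hyperk\"ahler, $q(\alpha,\alpha)=0$, and $\alpha$ is not rigid. Put $\ell=2$, take $\Sigma$ as above, and put $e=1$.

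In both cases, for every Ricci-flat metric $\omega$,
\begin{equation}\label{parallel}
\omega^{\ell-1}\wedge\Sigma\ \text{ is a positive constant multiple of }\ \omega^{n-1}.
\end{equation}
In Case B this holds because $\omega\wedge\Sigma$ is parallel and the holonomy group $Sp(k)$ acts irreducibly on $\C^n$. For a $\theta$-psh function $u$, define
\[
m_u=\frac{\langle\theta_u^e\rangle\wedge\beta^{n-e}}{\alpha^e\cdot[\beta]^{n-e}}.
\]

\begin{Lemma}\label{mass}
If $u$ has minimal singularities, then $m_u$ is a probability measure.
\end{Lemma}

\begin{proof}
In Case A, $u$ is bounded and the claim is clear. In Case B, take $S$ and $h$ from Lemma~\ref{nonrigid}. The nonzero form $dh\wedge d^ch$ is absolutely continuous, so $\langle S\rangle\neq0$. Let $\gamma$ be the class of $\langle S\rangle$.

Both $\gamma$ and $\alpha-\gamma$ are pseudoeffective, so they pair nonnegatively with the nef class $\alpha$. As $q(\alpha,\alpha)=0$, this forces $q(\alpha,\gamma)=0$. Also $q(\gamma,\gamma)\ge0$. The signature of $q$ now gives $\gamma=c\alpha$ with $c>0$. So $c^{-1}\langle S\rangle=\theta_{u_0}$ is a current in $\alpha$ that charges no pluripolar set, and $m_{u_0}(X)=1$. By monotonicity, $1=m_{u_0}(X)\le m_u(X)\le1$.
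\end{proof}

\subsection{A variational inequality}
Let $\omega_i=\theta+t_i\beta'+dd^c\varphi_i$ be Ricci-flat, where $t_i\downarrow0$, the $\varphi_i$ have mean zero, and $\varphi_i\to\varphi$ in $L^1$. In Case A we take $\beta'=\beta$. In Case B we allow any K\"ahler form $\beta'$, and we rescale it so that $q(\alpha,\beta')=q(\alpha,\beta)$.

For any $\theta$-psh function $u$, the functions $u-\varphi_i$ are $\omega_i$-psh and bounded in $L^1$. By \eqref{sup} they are uniformly bounded above. Thus $\varphi$ has minimal singularities.

\begin{Proposition}\label{variational}
There is $\kappa>0$ such that every $\theta$-psh function $u$ with minimal singularities satisfies
\[
\int_X(u-\varphi)\,(d\mu-dm_u)\ge\kappa\Var(u-\varphi).
\]
\end{Proposition}

\begin{proof}
The function $u-\varphi$ is defined and bounded outside a pluripolar set. By Lemma~\ref{mass} we may add a constant to $u$, and so assume that $u\ge\varphi$. Put $W_i=\int_X\omega_i^\ell\wedge\Sigma$, and fix $\delta\in(0,1)$.

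We first construct positive currents $S_i=\theta+t_i\beta'+dd^cu_i$ such that $u_i\to u$, both in $L^2$ and pointwise outside a pluripolar set, and
\begin{equation}\label{test}
\langle S_i^\ell\rangle\wedge\Sigma\ge(\delta-o(1))\,W_i\,m_u.
\end{equation}
In Case A take $u_i=u$. Then $S_i^n\ge\binom n\nu t_i^{n-\nu}\theta_u^\nu\wedge\beta^{n-\nu}$, and the mass of the right side is the leading term of $W_i=V(t_i)$.

In Case B, the class $\gamma=L\alpha+[\beta']-\delta[\beta]$ satisfies
\[
q(\gamma,\gamma)=2L(1-\delta)q(\alpha,\beta)+O(1)\qquad(L\to\infty).
\]
It is therefore pseudoeffective for some large $L$. Choose a positive current $R=L\theta+\beta'-\delta\beta+dd^c\rho$, and put $u_i=(1-Lt_i)u+t_i\rho$. For large $i$,
\[
S_i=(1-Lt_i)\theta_u+\delta t_i\beta+t_iR\ge0.
\]
Multilinearity and \eqref{parallel} give
\[
\langle S_i^2\rangle\wedge\Sigma\ge2\delta t_i(1-Lt_i)\,q(\alpha,\beta)\,m_u.
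\]
Since $W_i=2t_iq(\alpha,\beta)+O(t_i^2)$, this proves \eqref{test}.

Now $w_i=\max(u_i-\varphi_i,0)$ is a bounded $\omega_i$-psh function. Let $\tilde S_i=\omega_i+dd^cw_i$. Integrate by parts, keep only the term $j=\ell-1$, and use \eqref{parallel} and (C):
\begin{align*}
\int_Xw_i\,(\omega_i^\ell-\tilde S_i^\ell)\wedge\Sigma
&=\sum_{j=0}^{\ell-1}\int_Xdw_i\wedge d^cw_i\wedge\omega_i^j\wedge\tilde S_i^{\ell-1-j}\wedge\Sigma\\
&\ge\frac{W_i}n\int_X|\nabla w_i|_{\omega_i}^2d\mu\ \ge\ \kappa W_i\Var(w_i).
\end{align*}
Here $\kappa>0$ depends only on $n$ and the diameter bound. We have $\omega_i^\ell\wedge\Sigma=W_i\mu$. By plurifine locality, $\tilde S_i^\ell=\langle S_i^\ell\rangle$ on $\{w_i>0\}$. So \eqref{test} gives
\[
\int_Xw_i\,d\mu-(\delta-o(1))\int_Xw_i\,dm_u\ge\kappa\Var(w_i).
\]
We have $w_i\to u-\varphi$ in $L^2(\mu)$. Since $\limsup\varphi_i\le\varphi$, we also have $\liminf w_i\ge u-\varphi$ outside a pluripolar set, and hence $m_u$-a.e. Apply Fatou's lemma, and then let $\delta\to1$.
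\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}(1) and (2)]
In Case A or Case B, let $\varphi,\psi$ be two limits as above, and put $h=\psi-\varphi$. In Case B they may come from different rays. Proposition~\ref{variational} for $\varphi$, with $u=\psi$, gives
\[
\int_Xh\,(d\mu-dm_\psi)\ge\kappa\Var(h).
\]
The same proposition for $\psi$, with $u=(1-\eps)\psi+\eps\varphi$, gives $\int_Xh\,(d\mu-dm_u)\le0$. Here $m_u\ge(1-\eps)^em_\psi$ and both are probability measures, so $m_u\to m_\psi$ in total variation as $\eps\to0$. Since $h$ is bounded, $\int_Xh\,(d\mu-dm_\psi)\le0$. Therefore $\Var(h)=0$, and the two limit currents coincide. With Theorem~\ref{thm1}, Case A proves part (2).

For part (1), suppose first that $X$ is irreducible hyperk\"ahler. If $q(\alpha,\alpha)>0$, then $\alpha$ is big, and the weak limit is known to be unique (\cite{BEGZ}; see \cite[Theorem 2.3]{To25}). If $\alpha$ is rigid, uniqueness is immediate. Otherwise we are in Case B. So $\omega_t$ converges weakly, to a limit independent of $\beta$.

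A general holomorphic symplectic $X$ has a finite \'etale cover which is a product of a torus and of irreducible hyperk\"ahler manifolds \cite{Be}. The latter factors are simply connected, so $H^{1,1}$ of the cover splits and its Ricci-flat K\"ahler metrics are products. On the torus the flat form depends linearly on its class. Hence $\omega_t$ converges weakly on the cover, and so on $X$, to a limit independent of $\beta$. Theorem~\ref{thm1} completes the proof.
\end{proof}

\section{Examples and Applications}\label{sec:examples}

\subsection{Resolutions and fibrations}
We first check that $Z_T$ is the familiar space in the classical cases. Let $X^\circ$ be the complement of a proper analytic subset of $X$, and let $\pi:X^\circ\to B$ be a proper surjective holomorphic submersion with connected fibers. Suppose that $T=\pi^*\omega_B$ on $X^\circ$, for a K\"ahler metric $\omega_B$.

A function in $\Lip(T)$ is locally Lipschitz on $X^\circ$ and constant on the fibers, so it descends to a $1$-Lipschitz function on $(B,\omega_B)$. Conversely, the pullback of a bounded $1$-Lipschitz function on $B$ has square-integrable gradient on $X^\circ$, because $T$ has finite mass. It lies in $W^{1,2}(X)$, because $X\setminus X^\circ$ has real codimension at least two, and hence in $\Lip(T)$. Applying this to truncated distance functions shows that $Z_T$ is the completion of $(B,\omega_B)$. This recovers the descriptions of the limit in \cite{RZ,STZ} from weak convergence and the regularity of $T$ alone.

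\subsection{Tori}\label{sec:tori}
Let $X=\C^2/\Lambda$ and $T=dx_1\wedge dy_1$, which is the limit current along every ray to $\alpha=[T]$. Then $\Lip(T)$ consists of the $1$-Lipschitz functions of $z_1$ that are invariant under the first projection $\Lambda_1$ of $\Lambda$. Thus $Z_T=\C/\overline{\Lambda_1}$. If $\Lambda$ is generated by
\[
(1,0),\quad(\sqrt{-1},0),\quad(\sqrt{-2},1),\quad(0,\sqrt{-1}),
\]
then $Z_T$ is a circle. So $N(\alpha)$ can be odd, and $Z_T$ need not be a complex space.

Next let $X=E\times E$ for an elliptic curve $E$, with the flat product metric $\omega$, and let $\Phi(z_1,z_2)=(z_1,z_1+z_2)$. The forms $j^{-2}(\Phi^j)^*\omega$ converge smoothly to $T=dx_1\wedge dy_1$. Their diameters tend to zero, whereas $Z_T=E$. So pseudoeffectivity cannot be dropped from Assumption~\ref{ass}. This is the flat analogue of an example of Filip-Tosatti \cite{FT}.

\subsection{Hyperk\"ahler manifolds}
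\begin{Corollary}
Let $X^n$ be an irreducible hyperk\"ahler manifold, and let $\alpha\neq0$ be nef with $\alpha^n=0$. Along every ray to $\alpha$, the Ricci-flat metrics converge to the same compact metric space $Z_\alpha$, whose Hausdorff dimension is at most $n=\frac12\dim_\R X$. If $b_2(X)\ge7$ and no nonzero class in $H^2(X,\mathbb Q)$ is orthogonal to $\alpha$ for the Beauville-Bogomolov form, then $Z_\alpha$ is a point.
\end{Corollary}

\begin{proof}
By the Fujiki relation, $V(t)$ is a constant multiple of $q(\alpha+t\beta,\alpha+t\beta)^{n/2}$, so $\nu=n/2$. The first assertion follows from Theorems~\ref{thm2}(3) and~\ref{thm3}(1). Under the additional hypotheses, $\alpha$ is rigid by a theorem of Sibony-Soldatenkov-Verbitsky \cite[Theorem 2.1]{SSV}, and Theorem~\ref{thm2}(2) applies.
\end{proof}

Irrational classes with nontrivial limits do occur: Fu and Ouyang \cite{FO} construct one on a Kummer surface.

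\end{document}
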